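\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{stmaryrd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\graph}{\operatorname{graph}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\ch}[1]{\llbracket #1\rrbracket}

\begin{document}

\title[Entire area-minimizing surfaces mod 2]{Entire area-minimizing surfaces mod 2 in $\R^n$ are rational}
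\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all entire area-minimizing surfaces mod $2$ in $\R^n$, for every $n$ and with no hypothesis on area growth or topology. They are unions of explicit rational curves lying in mutually orthogonal directions, so none is nonorientable. We also prove that surfaces mod $2$ which minimize an integrand close to area are smoothly immersed in every codimension, and have genus zero in balls of a universal radius. The classification rests on an unoriented calibration argument at infinity. The regularity theorem combines it with an almost-monotonicity of density which is forced by the integrality of densities.
\end{abstract}

\maketitle

When Plateau's problem is posed with coefficients in $\Z_2$, orientation plays no role, and a solution may well be a M\"obius band. This leads to the following Bernstein-type problem.

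\begin{question}\label{q}
Which entire surfaces in $\R^n$ minimize area among all unoriented competitors? Can such a surface be nonorientable, or have positive genus?
\end{question}

Entire minimizers are the small-scale models for degenerating sequences of minimizers. The question therefore also asks whether a handle or a cross-cap of a least-area surface can be arbitrarily small.

The foundations are due to Federer and Morgan. Two-dimensional minimizers mod $2$ have isolated singularities \cite{Fed70}, their tangent cones are unions of mutually orthogonal planes \cite{Mor82}, and they obey a priori area bounds \cite{Mor86}. Morgan also showed how to prove minimality mod $2$ by summing the areas of projections \cite{Mor82,Mor84,Mor87}. These results control an entire minimizer near infinity, but leave open what happens in a compact region. Complete nonorientable minimal surfaces of finite total curvature do exist (see e.g.\ \cite{Oli86}), and spheres and projective planes with simple ends were studied by Ross \cite{Ros89}. Recently Lihn \cite{Lih26} bounded the total curvature of minimizers mod $2$ and deduced that, for surfaces, only finitely many topological types occur locally. In dimension three orientability fails: Liu \cite{Liu26} proved that the cone over the Veronese $\R\mathbb{P}^2$ is minimizing mod $2$.

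More is known in $\R^4$, where stability alone forces holomorphicity. This is due to Micallef \cite{Mic84} for oriented parabolic surfaces, and to Li--Wu--Zhou \cite{LWZ26} for complete immersions in general. In high codimension there are stable non-holomorphic surfaces of finite total curvature \cite{AMP02}, so stability is not enough. For integral currents, Edelen--Franco Reyna--Minter classified the entire minimizers of quadratic growth in $\R^4$ \cite{EFM26a}, and those in $\R^n$ which have density two or a multiplicity-one cone at infinity \cite{EFM26b}.

\vspace{3mm}

Our first theorem answers Question \ref{q} in all codimensions. Given $k\geq1$, distinct $a_1,\dots,a_k\in\C$, and non-zero $c_1,\dots,c_k\in\C$, consider
\begin{equation}\label{eq:curve}
(\C\cup\{\infty\})\setminus\{a_1,\dots,a_k\}\ni t\ \longmapsto\ \Big(\frac{c_1}{t-a_1},\dots,\frac{c_k}{t-a_k}\Big)\in\C^k .
\end{equation}
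Every coordinate is a M\"obius function, so this is a proper embedding. A \emph{standard curve of degree $k$} is the image of \eqref{eq:curve} under an affine isometric embedding $\C^k\to\R^n$. Its \emph{direction space} is the $2k$-dimensional linear subspace parallel to the image of $\C^k$.

\begin{theorem}\label{thm:main}
A non-zero $2$-cycle mod $2$ in $\R^n$ is area-minimizing if and only if it has the form
\[
T=\ch{C_1}+\dots+\ch{C_\ell},
\]
where $C_1,\dots,C_\ell$ are standard curves with mutually orthogonal direction spaces. In particular, every entire minimizer is a union of embedded orientable surfaces of genus zero, all holomorphic for one orthogonal complex structure on the sum of their direction spaces.
\end{theorem}

For $n\leq5$ the list consists of planes, pairs of orthogonal affine planes, and surfaces similar to $\{zw=1\}\subset\C^2$. The ``if'' direction is a direct application of Morgan's projection method, and the case $n=4$ can also be reached through the stability theorems above. The new content is the ``only if'' direction in arbitrary codimension.

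\vspace{3mm}

Our second theorem concerns anisotropic energies $\int F(x,T_xT)\,d\|T\|$. These have no monotonicity formula in general \cite{All74}. In codimension at least two, the best available result is Almgren's \cite{Alm68}, that the singular set has measure zero; see \cite{DR26} for a recent survey. For $F$ near the area integrand, a compactness argument as in \cite{SSA77} shows that the singular set has small dimension, but does not describe it. We obtain a full description.

Call $T$ \emph{immersed} in an open set $W$ if $\spt T\cap W$ is the image of a proper smooth immersion $X:\Sigma\to W$ of a surface, such that the multiple points form a closed discrete subset of $W$, and at each of them the tangent planes of the sheets are linearly independent. Say that $T$ has \emph{genus zero} in $W$ if in addition every component of $\Sigma$ embeds in $S^2$. This includes orientability.

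\begin{theorem}\label{thm:local}
There is a $\delta=\delta(n)>0$ with the following property. Let $F$ be a smooth integrand on $B_1\subset\R^n$ with $\|F-1\|_{C^3}\leq\delta$, and let $T$ be an $F$-minimizing $2$-cycle mod $2$ in $B_1$. Then $T$ is immersed in $B_1$. In the ball $B_\delta$ it has genus zero and at most $\lfloor n/2\rfloor-1$ singular points.
\end{theorem}

No smallness, and not even an area bound, is assumed on $T$. The statement about $B_\delta$ appears to be new even for $F\equiv1$. Riemannian area satisfies the hypothesis in small normal coordinate balls. So in a closed Riemannian manifold there is a radius below which no homologically minimizing surface mod $2$ has a handle or a cross-cap. Nothing of this kind holds over $\Z$: the curves $\{w^2=\eps p(z)\}$ can have bounded area in $B_1$ and arbitrarily large genus in $B_\delta$. We also obtain the optimal small-scale constant in the two-dimensional case of Lihn's estimate.

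\begin{cor}\label{cor:curv}
For each $\eps>0$ there is an $r=r(n,\eps)>0$ such that every area-minimizing $2$-cycle mod $2$ in $B_1\subset\R^n$ satisfies
\[
\int_{B_r}|A_T|^2\,d\|T\|\leq 8\pi\big(\lfloor n/2\rfloor-1\big)+\eps .
\]
Neither this constant nor the number of singular points in Theorem \ref{thm:local} can be lowered.
\end{cor}

The constants $\delta$ and $r$ come from compactness and are not explicit. We do not treat boundary points, or integrands far from area.

\vspace{3mm}

\textbf{Outline of the Proof:} We first classify entire minimizers, and then use them as blow-up models.

\emph{Step 1.} An entire minimizer has $k\leq n/2$ ends, with mutually orthogonal limit planes $P_i$. Each end is planar up to a logarithmic term and an error $O(r^{-1})$.

\emph{Step 2.} Let $J\pi_i$ be the unsigned Jacobian of the projection to $P_i$, so that $\sum_iJ\pi_i\leq1$. We cut each end along a large circle and span the circles by nearly flat discs. Minimality bounds the area of the compact part from above by that of the discs, while a degree argument mod $2$ bounds its projections from below. The two bounds differ by $O(R^{-2})$, so $\sum_iJ\pi_i\equiv1$. Deducing pointwise equality from asymptotic equality in this way is the ``calibrated at infinity'' technique of \cite{EFM26b}, where comparison with discs is also used to control logarithmic terms. That argument needs an orientation and a closed form, and we replace the form by Morgan's sum of Jacobians. Equality makes each projection holomorphic or antiholomorphic. This produces an orientation, and then a meromorphic function of degree one.

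\emph{Step 3.} For $F$ near $1$, the density ratio cannot drift across a non-integer value over many scales, since a blow-up would have non-integer density at infinity. This substitutes for monotonicity. We then induct on the density. The curves in Theorem \ref{thm:main} meet in the pattern of a forest, so gluing them across scales never creates genus.

\section{Preliminaries}\label{sec:prelim}

Throughout $n\geq3$. We write $B_r(x)$ for the open ball, $B_r=B_r(0)$, and $A_{b,a}=B_b\setminus\overline{B_a}$. The letter $c$ denotes constants depending only on $n$. Planes are two-dimensional, and $G$ is the Grassmannian of unoriented planes in $\R^n$.

\subsection*{Chains mod 2}
See \cite{Fle66} and \cite[4.2.26]{Fed69} for background. A rectifiable $2$-chain mod $2$ has the form $T=\ch{M}$ for a rectifiable set $M$, and addition is symmetric difference. We write $\|T\|=\cH^2\res M$, and $\bM(T)$ for the total mass. A \emph{cycle in $U$} is such a chain with locally finite mass and no boundary in the open set $U$. Its regular set $\reg T$ consists of the points near which $\spt T$ is a smooth embedded surface, and $\sing T=\spt T\setminus\reg T$.

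Let $\pi$ be the orthogonal projection to a plane, and let $J\pi$ be its unsigned Jacobian along $T$. The area formula and the constancy theorem give
\begin{equation}\label{eq:proj}
\bM(\pi_\#T)\leq\int J\pi\,d\|T\|,\qquad \pi_\#S=0\ \text{ for every compactly supported cycle } S .
\end{equation}
The inequality is an equality if $\pi$ is injective on $M\cap\{J\pi\neq0\}$.

An \emph{integrand} on $U$ is a smooth function $F:U\times G\to(0,\infty)$, and $\bF(T)=\int F(x,T_xT)\,d\|T\|$. A cycle $T$ in $U$ is \emph{$F$-minimizing} if
\[
\bF(T\res W)\leq\bF((T+S)\res W)
\]
for all open $W\subset\subset U$ and all cycles $S$ with compact support in $W$. It is \emph{area-minimizing} if this holds for $F\equiv1$. If $T=T'+T''$ is a sum of cycles with $\|T\|=\|T'\|+\|T''\|$, then $T'$ inherits the minimizing property.

We let $T_{x,r}$ be the image of $T$ under $y\mapsto(y-x)/r$. It minimizes the integrand $F(x+ry,P)$, whose $C^3$ distance to $1$ is at most that of $F$ when $r\leq1$. We also set
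\[
\Theta_T(x,r)=\frac{\|T\|(B_r(x))}{\pi r^2}.
\]

\subsection*{Compactness and cones}
The following bound is due to Morgan \cite{Mor86}. A proof is included in Appendix \ref{app:mass}.

\begin{lemma}\label{lem:mass}
If $\frac12\leq F\leq2$ and $T$ is $F$-minimizing in $B_{2r}(x)$, then $\Theta_T(x,r)\leq c$.
\end{lemma}

We use the next two standard theorems without proof.

\begin{theorem}[Compactness and $\eps$-regularity]\label{thm:compact}
Let $T_j$ be $F_j$-minimizing cycles in open sets $U_j$, with $\|F_j-1\|_{C^3(U_j\times G)}\to0$. Suppose each compact subset of an open set $U$ lies in $U_j$ for large $j$. Then, along a subsequence, there is an area-minimizing cycle $T$ in $U$ such that:
\begin{enumerate}
\item $T_j\to T$ locally in the flat topology, $\|T_j\|\to\|T\|$ as Radon measures, and the supports converge locally in the Hausdorff sense;
\item near any compact subset of $\reg T$, the set $\spt T_j$ is for large $j$ a single smooth normal graph over $\reg T$, and the graphing functions tend to $0$ in $C^2$.
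\end{enumerate}
\end{theorem}

Part (1) is the compactness theorem for flat chains with the usual comparison argument \cite[4.2.26, 5.1.6, 5.4.2]{Fed69}; the mass bounds come from Lemma \ref{lem:mass}. Part (2) is Almgren's regularity theorem \cite{Alm68}, \cite[5.3.14, 5.3.21]{Fed69}, followed by Schauder estimates. It requires the $F_j$ to be uniformly elliptic mod $2$, which we check in Appendix \ref{app:elliptic}. From now on, ``$T_j\to T$'' refers to the hypotheses and conclusions of Theorem \ref{thm:compact}.

\begin{theorem}[\cite{Fed70,Mor82}]\label{thm:cones}
An area-minimizing $2$-cycle mod $2$ has a discrete singular set. If it is a non-zero cone, then it is a sum of mutually orthogonal planes, each of multiplicity one.
\end{theorem}

Let $T$ be area-minimizing. It is stationary, so $\Theta_T(x,r)$ is non-decreasing in $r$, and is constant only if $T$ is a cone with vertex $x$. By Theorems \ref{thm:compact} and \ref{thm:cones}, the limit $\Theta_T(x)$ as $r\to0$ is an integer in $[0,n/2]$, and points of density one are regular. If $T$ is entire, then Lemma \ref{lem:mass} lets us blow down, and the limit $\Theta_T(\infty)$ as $r\to\infty$ is also an integer in $[0,n/2]$.

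On $\reg T$ we have $\Delta|y-x|^2=4$, so $\|T\|$ gives no mass to spheres. Hence, if $T_j\to T$, $x_j\to x$, $r_j\to r>0$ and $\overline{B_r(x)}\subset U$, then
\begin{equation}\label{eq:dens-conv}
\Theta_{T_j}(x_j,r_j)\to\Theta_T(x,r).
\end{equation}

\subsection*{Conical regions}
A cycle $T$ in $U\supset B_{2r}(x)$ is \emph{$(k,\eta)$-conical at $(x,r)$} if there are mutually orthogonal planes $P_1,\dots,P_k$ and smooth maps $u_i:P_i\cap A_{3,1/3}\to P_i^\perp$ such that
\[
|u_i|_{C^2}\leq\eta,\qquad \spt T_{x,r}\cap A_{2,1/2}=\bigcup_{i=1}^k\graph(u_i)\cap A_{2,1/2}.
\]

\begin{lemma}[Sheeting]\label{lem:sheet}
There are $\eta_0,\delta_0>0$, depending only on $n$, for which the following holds. Let $\eta\leq\eta_0$, and suppose $T$ is $(k,\eta)$-conical at $(x,r)$ for every $r$ in an interval $I\subset(0,\infty)$.
\begin{enumerate}
\item The set $\spt T\cap\{y:|y-x|\in I\}$ is a disjoint union of $k$ smooth annuli. Each meets every sphere $\del B_r(x)$, $r\in I$, transversally in one circle, of length $(2\pi+O(\eta))r$ and total geodesic curvature $2\pi+O(\eta)$.
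\item If $I=(0,b]$ with $b\leq1$, and $T$ is $F$-minimizing with $\|F-1\|_{C^3}\leq\delta_0$, then each annulus together with $x$ is a smooth embedded disc. The tangent planes of these discs at $x$ are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
On the set in (1), the function $|y-x|$ is proper as a map to $I$, and its gradient has length $1+O(\eta)$. After rescaling, each level set consists of $k$ curves which are $C^2$-close to unit circles in the planes $P_i$. The gradient flow gives the product structure, and (1) follows.

For (2), assume $x=0$ and $b=1$, and let $E$ be one of the annuli. By the coarea formula,
\[
\cH^2(E\cap B_r)=(1+O(\eta))\pi r^2\qquad\text{for all } r\leq1 .
\]
The boundary of $\ch{E\setminus B_r}$ in $B_1$ has mass $O(r)$. Letting $r\to0$ shows that $\ch{E}$ is a cycle in $B_1$, and so it is $F$-minimizing.

If no choice of $\eta_0,\delta_0$ made $0$ a regular point, we would have a sequence $\ch{E_j}$, singular at $0$, with $\eta_j\to0$ and $F_j\to1$. Its limit has density one at $0$ by \eqref{eq:dens-conv}, and so is regular there. This contradicts Theorem \ref{thm:compact}(2). Thus $E\cup\{0\}$ is smooth, and it is a disc. Finally, the $k$ tangent planes are limits of rescalings of the annuli, so they lie within $c\eta$ of a mutually orthogonal family. They are therefore independent if $\eta_0$ is small.
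\end{proof}

Let $T$ be area-minimizing and let $\eta>0$. By Theorems \ref{thm:compact} and \ref{thm:cones}, at each $x\in\spt T$ it is $(\Theta_T(x),\eta)$-conical at $(x,r)$ for all small $r$. So Lemma \ref{lem:sheet} recovers the known fact that $T$ is immersed, with $\Theta_T(x)$ sheets through $x$. In the same way, an entire minimizer is $(\Theta_T(\infty),\eta)$-conical at $(0,r)$ for all large $r$.

The domain $\Sigma$ of an immersed cycle can be identified with the set of pairs (point, germ of a sheet through it). So $\Sigma$ is determined by $T$, and being immersed is a local property. Having genus zero passes to open subsets.

\section{Asymptotics of the ends}

In this section and the next, $T$ is a non-zero area-minimizing cycle in $\R^n$, $k=\Theta_T(\infty)$, and $X:\Sigma\to\R^n$ is the associated proper minimal immersion. The surface $\Sigma$ may be disconnected or nonorientable.

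\begin{lemma}\label{lem:ends}
The surface $\Sigma$ is the union of a compact set and $k$ annular ends, and $X$ has finitely many multiple points. There are mutually orthogonal planes $P_1,\dots,P_k$, linear isometries $\iota_i:\C\to P_i$, and vectors $f_i,b_i\in\R^n$, such that the $i$-th end has a conformal coordinate $\zeta$, $|\zeta|\geq R_0$, in which
\begin{equation}\label{eq:end}
X=\iota_i(\zeta)+f_i\log|\zeta|+b_i+w_i(\zeta),\qquad |w_i|+|\zeta||Dw_i|=O(|\zeta|^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
The first sentence follows from Lemma \ref{lem:sheet}(1), applied on an interval $[r_0,\infty)$. For $r\geq r_0$ the surfaces $X^{-1}(\overline{B_r})$ all have the same Euler characteristic, and their boundaries have bounded total geodesic curvature. Since the Gauss curvature is non-positive, Gauss--Bonnet shows that $\Sigma$ has finite total curvature. It is complete because $X$ is proper.

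We apply the theorem of Chern--Osserman \cite{CO67} to the oriented double cover, to which each annular end lifts. It says that a complete oriented minimal surface of finite total curvature is conformally a closed Riemann surface with finitely many punctures, across which $\del X$ extends meromorphically. Hence on each end
\[
X=f\log|\zeta|+\operatorname{Re}\sum_{l\leq d}v_l\zeta^l,\qquad f\in\R^n,\quad v_l\in\C^n .
\]
If no positive power occurred, the conformality relation $\del X\cdot\del X=0$ would give $f=0$, and $X$ would be bounded on the end. So we may take $d\geq1$ and $v_d\neq0$, and then conformality gives $v_d\cdot v_d=0$. The leading term thus covers a plane $d$ times, and the end has area $(d+o(1))\pi r^2$ in $B_r$.

The numbers $d$ for the $k$ ends sum to $\Theta_T(\infty)=k$, so each equals $1$. Rescaling $\zeta$ gives \eqref{eq:end}. It follows that $\|T_{0,r}\|\to\sum_i\cH^2\res P_i$ as $r\to\infty$. By Theorems \ref{thm:compact} and \ref{thm:cones}, the $P_i$ are mutually orthogonal.
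\end{proof}

\section{Unoriented calibrations at infinity}

Given mutually orthogonal planes $P_1,\dots,P_k$, let $\pi_i$ be the orthogonal projection to $P_i$, and let $V=P_1\oplus\dots\oplus P_k$. The role of a calibration is played by the following form of Wirtinger's inequality (cf.\ \cite{Mor82}).

\begin{lemma}\label{lem:wirt}
On every plane $Q$ we have $\sum_iJ\pi_i\leq1$. Equality holds if and only if $Q\subset V$ and each $\pi_i|_Q$ is conformal or zero.
\end{lemma}

\begin{proof}
For an orthonormal basis $e,e'$ of $Q$,
\[
\sum_i|\pi_ie\wedge\pi_ie'|\leq\frac12\sum_i\big(|\pi_ie|^2+|\pi_ie'|^2\big)\leq1 .
\]
The first inequality is an equality exactly when, for each $i$, the vectors $\pi_ie$ and $\pi_ie'$ are orthogonal and of equal length. The second is an equality exactly when $e,e'\in V$.
\end{proof}

\begin{theorem}[Calibration at infinity]\label{thm:calib}
With the planes $P_i$ of Lemma \ref{lem:ends}, we have $\sum_iJ\pi_i=1$ on every tangent plane of $X$.
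\end{theorem}

\begin{proof}
Here $C$ denotes constants which depend on $T$ but not on $R$. For $R\gg R_0$, let $\Sigma_R\subset\Sigma$ be the compact surface obtained by deleting $\{|\zeta|>R\}$ from every end. Put $T_R=\ch{X(\Sigma_R)}$.

Fix a smooth function $\chi$ which vanishes on $[0,1/2]$ and has $\chi(1)=1$. Define
\[
Y_i(\zeta)=\iota_i(\zeta)+f_i\log R+b_i+\chi(|\zeta|/R)\,w_i(\zeta),\qquad|\zeta|\leq R .
\]
On $\{|\zeta|=R\}$ this map agrees with $X$ on the $i$-th end. The logarithmic term has been frozen to a constant, so \eqref{eq:end} gives
\[
|DY_i-\iota_i|\leq CR^{-2}.
\]
Consequently $\pi_i\circ Y_i$ is a diffeomorphism onto a domain $\Omega_i\subset P_i$ of area at most $CR^2$, and the image of $Y_i$ is a graph over $\Omega_i$ with slope at most $CR^{-2}$. For $j\neq i$ we have $\pi_j\circ\iota_i=0$, so $\pi_j\circ Y_i$ has Jacobian at most $CR^{-4}$. Writing $D_i$ for the chain given by the image of $Y_i$, we obtain
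\begin{equation}\label{eq:discs}
\bM(D_i)\leq|\Omega_i|+CR^{-2},\qquad\pi_{i\#}D_i=\ch{\Omega_i},\qquad\bM(\pi_{j\#}D_i)\leq CR^{-2}\quad(j\neq i).
\end{equation}

The chain $S=T_R+\sum_iD_i$ is a compactly supported cycle. Comparing $T$ with $T+S$ yields
\begin{equation}\label{eq:upper}
\bM(T_R)\leq\sum_i\bM(D_i)\leq\sum_i|\Omega_i|+CR^{-2}.
\end{equation}
On the other hand, $\pi_{i\#}S=0$ by \eqref{eq:proj}. Hence $\pi_{i\#}T_R=\ch{\Omega_i}+\sum_{j\neq i}\pi_{i\#}D_j$, and \eqref{eq:proj}, \eqref{eq:discs} give
\begin{equation}\label{eq:lower}
\int J\pi_i\,d\|T_R\|\geq\bM(\pi_{i\#}T_R)\geq|\Omega_i|-CR^{-2}.
\end{equation}
Summing \eqref{eq:lower} over $i$ and subtracting from \eqref{eq:upper}, we find
\[
\int_{\Sigma_R}\Big(1-\sum_iJ\pi_i\Big)\leq CR^{-2}.
\]
The integrand is continuous, non-negative by Lemma \ref{lem:wirt}, and independent of $R$. Letting $R\to\infty$ shows that it vanishes.
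\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $T$ is area-minimizing. Let $\Sigma'$ be a component of $\Sigma$, and let $I\subset\{1,\dots,k\}$ index its ends. There are no closed minimal surfaces in $\R^n$, so $I\neq\emptyset$. Put $z_i=\iota_i^{-1}\circ\pi_i\circ X:\Sigma'\to\C$. By Theorem \ref{thm:calib} and Lemma \ref{lem:wirt}, the $V^\perp$-component of $X$ is constant on $\Sigma'$, and each $z_i$ is weakly conformal. Each $z_i$ is also harmonic.

Let $\hat\Sigma$ be $\Sigma'$ with an orientation if one exists, and otherwise the oriented double cover of $\Sigma'$. In both cases $\hat\Sigma$ is a connected Riemann surface. The $1$-forms $\del z_i$ and $\del\bar z_i$ are holomorphic on $\hat\Sigma$, and weak conformality says that their product is zero. So one of them vanishes identically. That is, each $z_i$ is holomorphic or antiholomorphic on $\hat\Sigma$.

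If $\Sigma'$ were nonorientable, each $z_i$ would be invariant under the deck transformation of $\hat\Sigma$, which is antiholomorphic. Then each $z_i$ would be both holomorphic and antiholomorphic, hence constant, and so $X$ would be constant on $\Sigma'$. This is impossible, so $\Sigma'$ is orientable.

Filling in the ends of $\Sigma'$ now gives a closed Riemann surface $\overline{\Sigma'}$. Let $h_i$ be whichever of $z_i,\bar z_i$ is holomorphic. By \eqref{eq:end}, on the $j$-th end we have $|h_i|=O(\log|\zeta|)$ if $j\neq i$, and $|h_i|/|\zeta|\to1$ if $j=i$. Therefore $h_i$ extends meromorphically to $\overline{\Sigma'}$. It is constant if $i\notin I$, and it has exactly one pole, which is simple, if $i\in I$.

Since $I\neq\emptyset$, the surface $\overline{\Sigma'}$ carries a meromorphic function of degree one, and so is the Riemann sphere. Choose a coordinate $t$ on it in which the ends lie at finite points $a_i$, $i\in I$. Then $h_i=\mathrm{const}+c_i/(t-a_i)$ with $c_i\neq0$. Thus $X(\Sigma')$ is a standard curve with direction space $\bigoplus_{i\in I}P_i$. Different components have disjoint sets of ends, so their direction spaces are orthogonal.

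\vspace{2mm}

Conversely, let $T=\sum_\alpha\ch{C_\alpha}$ be as in the statement. Let $P_1,\dots,P_k$ be the images of the coordinate lines in all the direction spaces. These planes are mutually orthogonal, and $\sum_iJ\pi_i=1$ along $T$ by Lemma \ref{lem:wirt}. Each $\pi_i$ is injective on one of the curves and constant on the others. So if $W$ is bounded and $S$ is a cycle with compact support in $W$, then \eqref{eq:proj} and Lemma \ref{lem:wirt} give
\[
\bM(T\res W)=\sum_i\bM\big(\pi_{i\#}(T\res W)\big)=\sum_i\bM\big(\pi_{i\#}((T+S)\res W)\big)\leq\bM((T+S)\res W).\qedhere
\]
\end{proof}

We will need to know how the curves meet. The \emph{incidence graph} of $T=\sum_{\alpha=1}^\ell\ch{C_\alpha}$ has a vertex for each curve and each singular point, and an edge joining $C_\alpha$ to $p$ whenever $p\in C_\alpha$.

\begin{lemma}\label{lem:forest}
The incidence graph of a non-zero entire minimizer is a forest, and
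\[
\sum_{p\in\sing T}\big(\Theta_T(p)-1\big)\leq\ell-1\leq\Theta_T(\infty)-1 .
\]
\end{lemma}

\begin{proof}
After relabeling, a cycle in the graph has the form $p_0,C_1,p_1,\dots,C_m,p_m=p_0$, with distinct curves and with $p_\alpha\neq p_{\alpha-1}$. The vector $p_\alpha-p_{\alpha-1}$ lies in the direction space of $C_\alpha$. These vectors are non-zero, mutually orthogonal, and sum to zero, which is absurd.

The curves are embedded, so the vertex $p$ has degree $\Theta_T(p)$. A forest has fewer edges than vertices, which gives the first inequality. The second holds because every curve has an end.
\end{proof}

\section{Almost-monotonicity of density}

We now turn to general integrands. Compactness immediately gives approximate monotonicity between comparable scales. The point of the next lemma is that the errors do not accumulate.

\begin{lemma}\label{lem:mono}
For each $\eps>0$ there is a $\delta=\delta(n,\eps)>0$ such that, if $T$ is $F$-minimizing in $B_2(x)$ and $\|F-1\|_{C^3}\leq\delta$, then
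\[
\Theta_T(x,r)\leq\Theta_T(x,s)+\eps\qquad\text{for all }0<r\leq s\leq1 .
\]
\end{lemma}

\begin{proof}
Take $x=0$, and suppose the statement fails for some $\eps$ along a sequence $T_j$, $r_j\leq s_j$, with $F_j\to1$. Write $\theta_j(r)=\Theta_{T_j}(0,r)$. These ratios are bounded by Lemma \ref{lem:mass}. After passing to a subsequence, there are therefore $a\notin\Z$ and $\gamma>0$ with
\[
\theta_j(r_j)\geq a,\qquad\theta_j(s_j)\leq a-\gamma .
\]
Let $\rho_j=\sup\{\rho\in[r_j,s_j]:\theta_j(\rho)\geq a\}$. The function $\theta_j$ is left-continuous, so $\theta_j(\rho_j)\geq a$, while $\theta_j<a$ on $(\rho_j,s_j]$.

Along a further subsequence, $s_j/\rho_j\to\sigma\in[1,\infty]$ and $(T_j)_{0,\rho_j}\to T$, where $T$ is area-minimizing in $B_{2\sigma}$. By \eqref{eq:dens-conv}, $\Theta_T(0,1)\geq a$. If $\sigma<\infty$, then $\Theta_T(0,\sigma)\leq a-\gamma$, which contradicts monotonicity. If $\sigma=\infty$, then $T$ is entire and $\Theta_T(0,t)\leq a$ for all $t>1$. Monotonicity then gives $\Theta_T(\infty)=a$, although $\Theta_T(\infty)$ is an integer.
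\end{proof}

\section{Genus zero at a uniform scale}

Theorem \ref{thm:local} and Corollary \ref{cor:curv} both follow from the next proposition. No regularity of the $T_j$ is assumed in it.

\begin{prop}\label{prop:bubble}
Suppose $T_j\to T$ in $U$. Let $p\in U$ and $k=\Theta_T(p)$. Then there is a $\rho>0$ such that, for all large $j$, the cycle $T_j$ is immersed with genus zero in $B_\rho(p)$, and has at most $\max\{k-1,0\}$ singular points there.
\end{prop}

\begin{proof}
We induct on $k$. The cases $k=0,1$ follow from Theorem \ref{thm:compact}. Let $k\geq2$, assume the result for all smaller densities, and suppose it fails for $T_j$ and $p$.

Then for each large $m$ the conclusion fails in $B_{1/(2m)}(p)$ for infinitely many $j$. Choose such a $j=j(m)$ large enough, rescale by $1/m$ about $p$, and pass to a subsequence. We may thus assume that $p=0$, that $T_j\to\bC$ in $\R^n$ where $\bC$ is a sum of $k$ mutually orthogonal planes through $0$, and that the conclusion fails in $B_{1/2}$ for every $j$.

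Write $\Theta_j=\Theta_{T_j}$. By Lemma \ref{lem:mono} there are $\eps_j\to0$ with
\begin{equation}\label{eq:am}
\Theta_j(x,r)\leq\Theta_j(x,s)+\eps_j\qquad\text{for }x\in\overline{B_1},\quad0<r\leq s\leq1 .
\end{equation}

\emph{Choice of scale.} Define
\[
r_j=\inf\big\{r\in(0,1]:\ \Theta_j(x,r)\geq k-\tfrac12\text{ for some }x\in\overline{B_1}\big\}.
\]
Since $\Theta_j(0,r)\to k$ for each fixed $r$, we have $r_j\to0$. Passing to a subsequence, we are in one of two cases.

In Case A, $r_j>0$ for all $j$. We choose $x_j\in\overline{B_1}$ and $s_j\in[r_j,2r_j]$ with $\Theta_j(x_j,s_j)\geq k-\frac12$.

In Case B, $r_j=0$ for all $j$. For each $j$ there are then points $y_m\in\overline{B_1}$ and radii $t_m\to0$ with $\Theta_j(y_m,t_m)\geq k-\frac12$. We let $x_j$ be a limit point of the $y_m$, and put $s_j=0$.

In both cases
\begin{equation}\label{eq:low}
\Theta_j(x_j,r)\geq k-\tfrac12-\eps_j\qquad\text{for }s_j<r\leq1 .
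\end{equation}
In Case A this is \eqref{eq:am}. In Case B, apply \eqref{eq:am} at $y_m$ with outer radius $r-|y_m-x_j|$, and let $m\to\infty$.

By \eqref{eq:low} and \eqref{eq:dens-conv}, any limit point of the $x_j$ has density at least $k-\frac12>1$ in $\bC$. Hence $x_j\to0$ and $\Theta_j(x_j,1)\to k$. Using \eqref{eq:am} again, we get
\begin{equation}\label{eq:high}
\sup_{0<r\leq1}\Theta_j(x_j,r)\leq k+o(1).
\end{equation}

\emph{The neck region.} We claim there is an $L_0$ such that, for all large $j$,
\begin{equation}\label{eq:neck}
T_j\text{ is }(k,\eta_0)\text{-conical at }(x_j,r)\text{ whenever }r\in(0,1]\text{ and }r\geq L_0s_j .
\end{equation}
Otherwise, along a subsequence, there are radii $t_j\in(0,1]$ with $s_j/t_j\to0$ at which this fails. We may assume $(T_j)_{x_j,t_j}\to T'$ in $\R^n$.

If $t_j$ has a positive limit, then $T'=\bC$. If $t_j\to0$, then \eqref{eq:low} and \eqref{eq:high} give $k-\frac12\leq\Theta_{T'}(0,t)\leq k$ for all $t>0$. Since $\Theta_{T'}(0)$ is an integer, it equals $k$. So $\Theta_{T'}(0,t)$ is constant and $T'$ is a cone. Either way $T'$ is a sum of $k$ mutually orthogonal planes, and Theorem \ref{thm:compact} contradicts the choice of $t_j$. This proves \eqref{eq:neck}.

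In Case B we are now finished. By \eqref{eq:neck} and Lemma \ref{lem:sheet}(2), in $B_1(x_j)\supset B_{1/2}$ the cycle $T_j$ consists of $k$ discs meeting only at $x_j$, with independent tangent planes. This is a contradiction.

\emph{The blow-up in Case A.} Along a subsequence, $\tilde T_j=(T_j)_{x_j,s_j}$ converges to an entire minimizer $\tilde T$. It is non-zero by \eqref{eq:low}, and $\Theta_{\tilde T}(\infty)\leq k$ by \eqref{eq:high}.

Fix $y\in\R^n$ and $0<t<\frac12$. For large $j$ we have $x_j+s_jy\in B_1$ and $ts_j<r_j$, so $\Theta_{\tilde T_j}(y,t)<k-\frac12$ by the definition of $r_j$. Passing to the limit and using integrality, we find
\[
\Theta_{\tilde T}(y)\leq k-1\qquad\text{for all }y\in\R^n .
\]
The inductive hypothesis therefore applies to $\tilde T_j\to\tilde T$ at every point.

By Theorem \ref{thm:main}, $\tilde T=\sum_\alpha\ch{C_\alpha}$ is a sum of standard curves. Choose $L\geq L_0$ so that $\sing\tilde T\subset B_L$ and the curves are transverse to $\del B_L$. Then choose $\rho>0$ so small that:
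\begin{itemize}
\item the balls $\overline{B_{2\rho}(q)}$, $q\in\sing\tilde T$, are disjoint and lie in $B_L$;
\item each curve through $q$ meets $\del B_\rho(q)$ transversally in one circle, and the other curves miss $\overline{B_{2\rho}(q)}$;
\item for large $j$, the cycle $\tilde T_j$ has genus zero in $B_{2\rho}(q)$, with at most $\Theta_{\tilde T}(q)-1$ singular points there.
\end{itemize}
Let $W=\overline{B_L}\setminus\bigcup_qB_\rho(q)$. By Theorem \ref{thm:compact}, for large $j$ the set $\spt\tilde T_j\cap W$ is a smooth surface diffeomorphic to $\bigsqcup_\alpha(C_\alpha\cap W)$, with corresponding boundary circles. In particular $\tilde T_j$ is immersed near $\overline{B_L}$. By Lemma \ref{lem:forest}, it has at most $k-1$ singular points there.

\emph{Gluing.} The domain of this immersion over $\overline{B_L}$ is assembled from compact connected pieces of genus zero. These are the components over $W$ and the components over the balls $\overline{B_\rho(q)}$. Form a graph with a vertex for each piece, and an edge for each circle along which two pieces are joined.

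There is exactly one such circle for each pair $(C_\alpha,q)$ with $q\in C_\alpha$. So this graph maps to the incidence graph of $\tilde T$, injectively on edges. A cycle in it would give a closed walk without repeated edges in a forest, so by Lemma \ref{lem:forest} it has no cycles. If we make the gluings one at a time, each therefore joins two different connected surfaces along one boundary circle. This operation preserves orientability and genus zero. Hence $\tilde T_j$ has genus zero in $B_L$.

Finally, by \eqref{eq:neck} and Lemma \ref{lem:sheet}(1), passing from $\overline{B_{Ls_j}(x_j)}$ to $B_1(x_j)$ only attaches an embedded collar to each boundary circle. So $T_j$ has genus zero and at most $k-1$ singular points in $B_1(x_j)\supset B_{1/2}$. This contradiction completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Suppose the assertion about $B_\delta$ fails for each $\delta=1/j$, with counterexamples $T_j$. Along a subsequence $T_j\to T$ in $B_1$, and $\Theta_T(0)\leq\lfloor n/2\rfloor$. Proposition \ref{prop:bubble} at $p=0$ then gives a contradiction. So the assertion holds for some $\delta(n)>0$. Applying it to $T_{x,1-|x|}$ for each $x\in B_1$ shows that $T$ is immersed in all of $B_1$.
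\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curv}]
Suppose the estimate fails for minimizers $T_j$ and radii $r_j\to0$. We may assume $T_j\to T$ in $B_1$. Let $k=\Theta_T(0)$; then $k\geq1$ because the supports converge.

Given a small $\eta>0$, choose $\rho$ so that $T$ is $(k,\eta)$-conical at $(0,\rho)$, and so that $T_j$ has genus zero in $B_{2\rho}$ for large $j$. Let $\Sigma_j$ be the domain of the immersion of $T_j$ over $\overline{B_\rho}$. By $C^2$ convergence near $\del B_\rho$, for large $j$ it has $k$ boundary circles, with total geodesic curvature at most $2\pi k+c\eta$. Since its components have genus zero, $\chi(\Sigma_j)\geq2-k$. The Gauss equation $|A|^2=-2K$ and Gauss--Bonnet give
\[
\int_{\Sigma_j}|A|^2=2\int_{\del\Sigma_j}\kappa-4\pi\chi(\Sigma_j)\leq8\pi(k-1)+c\eta .
\]
As $k\leq\lfloor n/2\rfloor$, this is a contradiction once $c\eta<\eps$.

For optimality, take $k=\lfloor n/2\rfloor$. The same formula shows that a standard curve of degree $k$ has $\int|A|^2=8\pi(k-1)$, and scaling concentrates this integral in any given ball. Next, let $P_1,\dots,P_k$ be mutually orthogonal planes, and let $q_2,\dots,q_k$ be distinct points of $P_1$ close to $0$. By Theorem \ref{thm:main}, the cycle $\ch{P_1}+\sum_{i\geq2}\ch{q_i+P_i}$ is minimizing, and its singular points are exactly $q_2,\dots,q_k$.
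\end{proof}

\appendix

\section{The mass bound}\label{app:mass}

\begin{proof}[Proof of Lemma \ref{lem:mass}]
Assume $x=0$ and $r=1$, and put $m(s)=\|T\|(B_s)$. For almost every $s\in(1,3/2)$, the $1$-cycle $\Gamma=\del(T\res B_s)$ has mass at most $m'(s)$.

Let $\eps\leq\eps_0(n)$, and consider the cubical grid with vertex set $\eps\Z^n$. The deformation theorem mod $2$ \cite{Fle66} gives $\Gamma=\Gamma'+\del Q$, where $\Gamma'$ is a cycle made of grid edges, $\bM(Q)\leq c\eps m'(s)$, and both chains lie in $\overline{B_{7/4}}$. The union of the closed grid cells contained in $\overline{B_{7/4}}$ is star-shaped about $0$. So $\Gamma'=\del Q'$ for a sum $Q'$ of grid squares in that ball. Each square occurs at most once, and hence $\bM(Q')\leq c\eps^{2-n}$.

Replacing $T\res B_s$ by $Q+Q'$, and using $\frac12\leq F\leq2$, we obtain
\[
m(s)\leq c_1\eps\,m'(s)+c_1\eps^{2-n}
\]
with $c_1=c_1(n)$. If $m(1)\leq2c_1\eps_0^{2-n}$ we are done. Otherwise, for each $s$ choose $\eps\leq\eps_0$ with $c_1\eps^{2-n}=m(s)/2$. This gives $m'\geq c^{-1}m^{1+1/(n-2)}$ almost everywhere on $(1,3/2)$. The non-increasing positive function $m^{-1/(n-2)}$ thus has derivative at most $-c^{-1}$ almost everywhere on that interval. It follows that $m(1)^{-1/(n-2)}\geq c^{-1}$.
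\end{proof}

\section{Ellipticity near the area integrand}\label{app:elliptic}

\begin{lemma}
Let $F:G\to\R$ satisfy $\|F-1\|_{C^2}\leq\delta$, with $\delta=\delta(n)$ small. Let $D$ be a flat disc in a plane $P$, and let $S$ be a compactly supported chain mod $2$ with $\del S=\del D$. Then
\[
\bF(S)-\bF(D)\geq\tfrac12\big(\bM(S)-\bM(D)\big).
\]
\end{lemma}

\begin{proof}
Put $H=F-\frac12$. For a linear map $B:P^\perp\to P$, consider the retraction $L=\pi_P+B\pi_{P^\perp}$ onto $P$. If $Q$ is the graph of $A:P\to P^\perp$, then the Jacobian of $L$ on $Q$ is
\[
J_QL=\frac{|\det(1+BA)|}{\sqrt{\det(1+A^TA)}} .
\]
We can therefore choose $B$, with $|B|\leq c\delta$, so that $H(Q)-H(P)J_QL$ vanishes to first order at $Q=P$.

Near $P$, this function is $c\delta$-close in $C^2$ to $\frac12(1-J_Q\pi_P)$, which has a non-degenerate minimum at $P$. Away from $P$, it is $c\delta$-close to the same function in $C^0$, and that function is positive there. Hence $H(Q)\geq H(P)J_QL$ for all $Q$ when $\delta$ is small. Since $L_\#S=D$ by the constancy theorem, integrating over $S$ gives $\int H\,d\|S\|\geq H(P)\bM(D)$, as required.
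\end{proof}

\end{document}
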